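\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Minimizing Algebraic Hypercones]{Area-Minimizing Algebraic Hypercones of Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The real part of the determinant of a complex $d\times d$ matrix vanishes on a minimal hypercone in $\RR^{2d^2}$.
We prove that this cone minimizes area for every $d$.
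Hence there are irreducible, area-minimizing, algebraic hypercones of every degree.
We also decide for which simple complex Jordan algebras the analogous cone is minimizing.
\end{abstract}

\maketitle

\section{Introduction}

The first singular area-minimizing hypersurface to be found was a quadric, the Simons cone $\{|x|=|y|\}\subset\RR^4\times\RR^4$~\cite{simons,BDG}.
The classical examples that followed~\cite{lawson,ferus-karcher,lawlor} are cones over isoparametric hypersurfaces.
They too are algebraic, and by M\"unzner's theorem~\cite{munzner} their degrees are at most six.

Hsiang~\cite{hsiang} asked how large the degree of an irreducible algebraic minimal hypercone in $\RR^N$ can be.
Tkachev~\cite{tkachev} showed that the real determinant gives examples of every degree.
However, those cones are singular in codimension three, so they do not minimize area.
This leaves the question of whether \emph{minimizing} algebraic hypercones can have arbitrarily large degree.
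We know of no earlier example of degree greater than six.

In this paper, we show that every degree occurs.
We give the space $\CC^{d\times d}$ of complex matrices the norm $|Z|^2=\tr(ZZ^*)$, and we identify it with $\RR^{2d^2}$.

\begin{theorem}\label{matrix-intro-theorem}
For every $d\ge 1$, the cone
\[
   C_d := \{Z\in \CC^{d\times d}: \Real(\det Z)=0\}
\]
is area-minimizing.
The polynomial $\Real\det$ is irreducible, and it divides every real polynomial that vanishes on $C_d$.
\end{theorem}

Here a hypercone is {\bf area-minimizing} if it bounds a set $E$ such that $\Per(E;B)\le \Per(F;B)$ whenever $B$ is an open ball and $E\triangle F\Subset B$.

\begin{corollary}\label{degree-corollary}
If $N\ge 2d^2$, then $\RR^N$ contains an irreducible, area-minimizing, algebraic hypercone of degree exactly $d$.
\end{corollary}

To get the corollary, take the product of $C_d$ with a Euclidean space.

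That $C_d$ is a minimal variety is due to Hoppe and Tkachev~\cite{hoppe-tkachev}; the new point is that it minimizes.
Varieties of real matrices, and of real skew-symmetric matrices, of bounded rank were shown to be minimizing in most cases by Kerckhove and Lawlor~\cite{kerckhove-lawlor} and by Cui, Jiao, and Xu~\cite{CJX}.
In both families the hypersurfaces are among the exceptions.

Our proof is by subcalibration, a method that goes back to~\cite{BDG}.
We use it in the form given by De Philippis and Paolini~\cite{DP}, who treated the Simons cone by means of the function $|x|^4-|y|^4$.
The function that works for $C_d$ is the polynomial
\begin{equation}\label{u-intro}
   u(Z)=\Real(\det Z)\prod_{i<j}(\sigma_i^2+\sigma_j^2),
\end{equation}
where $\sigma_1,\dots,\sigma_d$ are the singular values of $Z$.
The cone $C_2$ is the Simons cone, and for $d=2$ the function~\eqref{u-intro} is a multiple of theirs.

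The same argument applies to other determinants.
Let $V$ be the complexification of a simple Euclidean Jordan algebra of rank $r\ge 2$ and Peirce constant $a$, and let $f:V\to\CC$ be its determinant, a polynomial of degree $r$.
The possibilities are as follows~\cite{FK}.
\[
\begin{array}{l|c|c|c}
 V & f & r & a \\ \hline
 \text{symmetric $r\times r$ matrices} & \det & r & 1\\
 \text{all $r\times r$ matrices} & \det & r & 2\\
 \text{skew-symmetric $2r\times 2r$ matrices} & \Pf & r & 4\\
 \text{the exceptional algebra $\CC^{27}$} & \text{the cubic norm} & 3 & 8\\
 \CC^{n},\ n\ge 3 & \tfrac12\sum z_j^2 & 2 & n-2
\end{array}
\]
We give $V$ its standard Hermitian norm, and we write $N=2r+ar(r-1)$ for its real dimension.

\begin{theorem}\label{general-intro-theorem}
The cone $C=\{\Real f=0\}\subset V$ is area-minimizing if and only if $a\ge 2$.
In that case, it is uniquely and strictly minimizing.
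\end{theorem}

The last assertion is made precise in Corollary~\ref{strict-corollary}.
The last line of the table gives the quadrics $\{|x|=|y|\}\subset \RR^n\times\RR^n$, so the theorem includes the known fact that they minimize exactly when $n\ge 4$.

Sections~\ref{degree-section} and~\ref{density-section} describe the geometry of the cones $C_d$.
For $d\ge 2$, they are not cylinders.
Their singular sets have $d-1$ strata, along which the tangent cones are $C_2,\dots,C_d$ times Euclidean spaces.
The density of $C_d$ at the origin is at least $\sqrt d$.

\begin{remark}
Corollary~\ref{degree-corollary} shows that any bound on the degree of an irreducible minimizing algebraic hypercone in $\RR^N$ must be at least $\lfloor\sqrt{N/2}\rfloor$.
We do not decide whether such a bound exists for a fixed $N$, nor whether every degree occurs for cones with an isolated singularity.
\end{remark}

\section{The Subcalibration Inequality}

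The following is the subcalibration principle of~\cite{DP}, with a small exceptional set allowed.

\begin{lemma}\label{subcalibration}
Let $E\subset\RR^N$ have locally finite perimeter, and let $K$ be a closed set with $\Hh^{N-1}(K)=0$.
Let $\xi$ be a smooth unit vector field on $\RR^N\setminus K$ that equals the inner unit normal of $E$ at $\Hh^{N-1}$-almost every point of $\partial^*E$.
Suppose that $\Div\xi\ge 0$ on $E\setminus K$ and that $\Div \xi\le 0$ on the complement of $E\cup K$.
If $B$ is an open ball and $E\triangle F\Subset B$, then
\begin{equation}\label{excess}
   \Per(F;B)\ge \Per(E;B)+\int_{E\triangle F}|\Div \xi|.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\Per(F;B)<\infty$.
Given $\epsilon>0$, cover $K\cap\overline B$ by finitely many open balls $\BB(p_i,\rho_i)$ with $p_i\in K$, $\rho_i<\epsilon$, and $\sum\rho_i^{N-1}<\epsilon$.
Choose smooth functions $\phi_i$ with values in $[0,1]$ that vanish on $\BB(p_i,\rho_i)$, equal $1$ outside $\BB(p_i,2\rho_i)$, and satisfy $|\nabla\phi_i|\le 2/\rho_i$.
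Let $\phi=\prod\phi_i$.
Then $\phi\xi$ is smooth near $\overline B$, and $\int|\nabla\phi|\le c_N\epsilon$.

If $n_F$ is the inner unit normal of $F$, then
\[
  \int(\chi_E-\chi_F)\Div(\phi\xi)
  =\int_{B\cap\partial^*F}\phi\,\xi\cdot n_F\,d\Hh^{N-1}-\int_{B\cap\partial^*E}\phi\,d\Hh^{N-1}.
\]
By the sign hypothesis, $(\chi_E-\chi_F)\Div\xi=|\Div\xi|$ on $(E\triangle F)\setminus K$.
Hence
\[
  \int_{E\triangle F}\phi\,|\Div\xi|+\int_{B\cap\partial^*E}\phi\,d\Hh^{N-1}
  \le \Per(F;B)+c_N\epsilon.
\]
As $\epsilon\to0$, the functions $\phi$ tend to $1$ at each point outside $K$, so~\eqref{excess} follows from Fatou's lemma.
\end{proof}

We will take $\xi=\nabla u/|\nabla u|$, where $u$ has the form
\[
   u=e^G\cos\theta
\]
and $\theta$ is the argument of a holomorphic function.
Write
\[
   S=|\nabla\theta|^2,\qquad Q=|\nabla G|^2,\qquad D=Q\cos^2\theta+S\sin^2\theta.
\]
Suppose that $S$ and $Q$ are positive, and that
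\begin{equation}\label{orthogonal}
   \Delta\theta=0,\qquad
   \nabla\theta\cdot\nabla G=\nabla\theta\cdot\nabla S=\nabla\theta\cdot\nabla Q=0.
\end{equation}
Then $\nabla u=e^GY$, where
\[
   Y=\cos\theta\,\nabla G-\sin\theta\,\nabla\theta,
\]
and $|Y|^2=D$.
Thus $\xi=D^{-1/2}Y$ and
\[
   D^{3/2}\Div\xi=D\Div Y-\tfrac12\,Y\cdot\nabla D.
\]
By~\eqref{orthogonal},
\begin{align*}
   \Div Y&=\cos\theta\,(\Delta G-S),\\
   Y\cdot\nabla D&=\cos\theta\left(\cos^2\theta\,\nabla G\cdot\nabla Q+\sin^2\theta\,\nabla G\cdot\nabla S+2\sin^2\theta\,S(Q-S)\right).
\end{align*}
Collecting terms gives

\begin{proposition}\label{divergence-proposition}
Under these hypotheses,
\[
   D^{3/2}\Div\xi=\cos\theta\left(A_1\cos^2\theta+A_2\sin^2\theta\right),
\]
where
\begin{align*}
   A_1&=Q\,(\Delta G-S)-\tfrac12\nabla G\cdot\nabla Q,\\
   A_2&=S\,(\Delta G-Q)-\tfrac12\nabla G\cdot\nabla S.
\end{align*}
\end{proposition}

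So $\Div\xi$ has the sign of $u$ provided $A_1$ and $A_2$ are nonnegative.
In the next section we find such a $G$ when $\theta$ is the argument of a determinant.

\section{Determinants}

Let $V$, $f$, $r$, and $a$ be as in the introduction.
Each $z\in V$ has singular values $\sigma_1\ge\dots\ge\sigma_r\ge0$, and $|f|=\prod\sigma_i$.
Every symmetric polynomial in $\sigma_1^2,\dots,\sigma_r^2$ is a polynomial on $V$.
The set
\[
   V_0=\{\sigma_1>\dots>\sigma_r>0\}
\]
is open and has full measure.
These facts are reviewed in Section~\ref{singular-section}.
Let
\[
   w=\prod_{i<j}(\sigma_i^2+\sigma_j^2),\qquad u=w\,\Real f,\qquad K=\{f=0\}.
\]
Thus $w$ and $u$ are homogeneous polynomials, and $w>0$ outside $K$.

\begin{theorem}\label{main-calculation}
The vector field $\xi=\nabla u/|\nabla u|$ is smooth on $V\setminus K$.
If $a\ge2$, then
\[
   u\Div\xi\ge0\quad\text{on $V\setminus K$},
\]
and the inequality is strict on $V_0\setminus\{u=0\}$.
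\end{theorem}

\begin{proof}
Where $u\ne0$, Euler's identity shows that $\nabla u\neq0$.
Where $u=0$ and $f\ne0$, we have $\nabla u=w\nabla\Real f$, which is nonzero by Euler's identity for $f$.
Hence $\xi$ is smooth on $V\setminus K$.
By continuity, it suffices to prove the inequality on $V_0$.

There $u=e^G\cos\theta$, where $\theta=\arg f$ and
\[
   G=\sum_i\log\sigma_i+\sum_{i<j}\log(\sigma_i^2+\sigma_j^2).
\]
We write
\[
   x_i=\sigma_i^2,\qquad y_i=\frac1{x_i},\qquad m_i=\sum_{j\ne i}\frac1{x_i+x_j},\qquad g_i=1+2x_im_i,
\]
and we use subscripts on $G$ for derivatives with respect to the $\sigma_i$.
Note that
\[
   G_i=\frac{g_i}{\sigma_i},\qquad g_i>1.
\]
By Lemma~\ref{polar-lemma} below,
\[
   S=\sum_i y_i,\qquad Q=\sum_i y_ig_i^2,
\]
and the hypotheses~\eqref{orthogonal} hold.
We must show that $A_1>0$ and $A_2\ge 0$.

We first compute $\Delta G$.
Let
\[
   R=\sum_{i<j}\frac1{x_i+x_j},\qquad
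   T=\sum_{i<j}\ \sum_{k\ne i,j}\frac{x_k}{(x_i+x_k)(x_j+x_k)}.
\]
Then $\sum m_i=2R$ and $\sum x_im_i^2=R+2T$, so
\[
   Q=\sum_i\left(y_i+4m_i+4x_im_i^2\right)=S+12R+8T.
\]
Also,
\[
   \sum_i\left(G_{ii}+\frac{G_i}{\sigma_i}\right)=\sum_i\sum_{j\ne i}\frac{4x_j}{(x_i+x_j)^2}=4R,
\]
and, for $i\ne j$,
\[
   \frac{\sigma_iG_i-\sigma_jG_j}{x_i-x_j}
   =\frac{2}{x_i+x_j}+\sum_{k\ne i,j}\frac{2x_k}{(x_i+x_k)(x_j+x_k)}.
\]
Therefore $\Delta G=4R+4a(R+T)$ by~\eqref{laplacian}.
That is,
\begin{equation}\label{delta-G}
   \Delta G=Q-S+\eta,\qquad\text{where $\eta=4(a-2)(R+T)$}.
\end{equation}
The hypothesis $a\ge2$ enters only through the inequality $\eta\ge0$.

Since $(y_i+y_j)/(x_i+x_j)=y_iy_j$, we have
\begin{equation}\label{key}
   \sum_iy_i^2(g_i-1)=2\sum_iy_im_i=2\sum_{i<j}y_iy_j.
\end{equation}
Thus
\[
   -\tfrac12\nabla G\cdot\nabla S=\sum_iy_i^2g_i=S^2,
\]
and so, by~\eqref{delta-G},
\begin{equation}\label{A2}
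   A_2=S(\eta-S)+S^2=\eta S.
\end{equation}

To find $A_1$, we evaluate the Hessian of each term of $G$ on the vector $(G_i)$:
\begin{align*}
\tfrac12\nabla G\cdot\nabla Q
&=\sum_{i,j}G_{ij}G_iG_j\\
&=-\sum_iy_i^2g_i^2+\sum_{i<j}\left(\frac{2(y_ig_i^2+y_jg_j^2)}{x_i+x_j}-\frac{4(g_i+g_j)^2}{(x_i+x_j)^2}\right)\\
&=\sum_iy_i^2g_i^2(g_i-2)-4\sum_{i<j}\frac{(g_i+g_j)^2}{(x_i+x_j)^2}.
\end{align*}
(The last step uses $2m_i=y_i(g_i-1)$.)
On the other hand,
\[
   Q(Q-2S)=\sum_iy_i^2g_i^2(g_i^2-2)+2\sum_{i<j}y_iy_j\left((g_i^2-1)(g_j^2-1)-1\right).
\]
By~\eqref{delta-G}, $A_1=\eta Q+Q(Q-2S)-\frac12\nabla G\cdot\nabla Q$.
Substituting the two formulas above, and using~\eqref{key} to rewrite the term $-2\sum_{i<j}y_iy_j$, we get
\begin{equation}\label{A1}
\begin{aligned}
   A_1&=\eta Q+\sum_iy_i^2(g_i^3-1)(g_i-1)+2\sum_{i<j}y_iy_j(g_i^2-1)(g_j^2-1)\\
   &\qquad+4\sum_{i<j}\frac{(g_i+g_j)^2}{(x_i+x_j)^2}.
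\end{aligned}
\end{equation}
Since $g_i>1$ and $\eta\ge0$, we see from~\eqref{A1} and~\eqref{A2} that $A_1>0$ and $A_2\ge0$.
The theorem now follows from Proposition~\ref{divergence-proposition}.
\end{proof}

\begin{corollary}\label{strict-corollary}
Suppose that $a\ge2$.
Then $C=\{\Real f=0\}$ is the boundary of $E=\{\Real f>0\}$, and it is area-minimizing.
Furthermore, if $B$ is an open ball and $E\triangle F\Subset B$, then
\begin{enumerate}[\upshape(1)]
\item $\Per(F;B)>\Per(E;B)$ unless $E\triangle F$ has measure zero;
\item if $\BB(0,\epsilon)\subset B$ and $\Per(F;\BB(0,\epsilon))=0$, then
\[
   \Per(F;B)\ge\Per(E;B)+c\,\epsilon^{N-1},
\]
where $c>0$ depends only on $V$.
\end{enumerate}
\end{corollary}

\begin{proof}
Because $f$ is an open map, $\partial E=C$ and $C\setminus K$ is dense in $C$.
The set $E$ is semialgebraic, so it has locally finite perimeter.
The complex hypersurface $K$ has real dimension $N-2$.
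The set $C\setminus K$ is a smooth hypersurface, and along it $\xi$ is the inner unit normal of $E$.
By Theorem~\ref{main-calculation}, Lemma~\ref{subcalibration} applies, and $\Div\xi\ne0$ almost everywhere.
This proves that $C$ is minimizing, and it proves~(1).

In case~(2), $\chi_F$ is constant almost everywhere in $\BB(0,\epsilon)$.
Hence, up to a null set, $E\triangle F$ contains $\BB(0,\epsilon)\cap E$ or $\BB(0,\epsilon)\setminus E$.
Since $\Div\xi$ is homogeneous of degree $-1$, the integral of $|\Div\xi|$ over either set is at least $c\,\epsilon^{N-1}$.
\end{proof}

This proves the ``if'' part of Theorem~\ref{general-intro-theorem}.
Since $C_1$ is a line, it also proves the first assertion of Theorem~\ref{matrix-intro-theorem}.

\section{Singular Values}\label{singular-section}

We use the following standard facts about $V$; see~\cite[Chapters VIII and X]{FK} and~\cite{loos}.
There are orthonormal vectors $c_1,\dots,c_r$ in $V$ and a compact group $U$ of unitary transformations of $V$ with these properties.
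\begin{enumerate}[\upshape(a)]
\item $f(\sum s_jc_j)=\prod s_j$, and for each $k\in U$, $f\circ k$ is $f$ times a constant of modulus one.
\item Each $z\in V$ is $k(\sum\sigma_jc_j)$ for some $k\in U$ and for unique numbers $\sigma_1\ge\dots\ge\sigma_r\ge0$.
The elementary symmetric functions of the $\sigma_j^2$ are real polynomials on $V$.
\item Let $\mathfrak a$ be the real span of the $c_j$.
At each point of $\mathfrak a\cap V_0$, the normal space to the $U$-orbit is $\mathfrak a$.
\item The image of Lebesgue measure under $z\mapsto(\sigma_1,\dots,\sigma_r)$ is a constant times $W\,d\sigma$, where
\[
   W=\prod_i\sigma_i\prod_{i<j}(\sigma_i^2-\sigma_j^2)^a.
\]
\end{enumerate}

Theorem~\ref{matrix-intro-theorem} needs only the case $V=\CC^{r\times r}$, where no Jordan theory is involved.
There $U$ consists of the maps $Z\mapsto k_1Zk_2$ with $k_1$ and $k_2$ unitary, the $c_j$ are the diagonal matrix units, and~(b) is the singular value decomposition.
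The tangent vectors to the orbit of $\Lambda=\sum\sigma_jc_j$ are the matrices $X\Lambda+\Lambda X'$ with $X$ and $X'$ skew-Hermitian.
The $(j,j)$ entry of such a matrix is $\sigma_j(X_{jj}+X'_{jj})$, which is imaginary.
The $(i,j)$ entry and the conjugate of the $(j,i)$ entry are
\[
   \sigma_jX_{ij}+\sigma_iX'_{ij}\quad\text{and}\quad-(\sigma_iX_{ij}+\sigma_jX'_{ij}),
\]
and this complex-linear map of $(X_{ij},X'_{ij})$ has determinant $\sigma_i^2-\sigma_j^2$.
Properties~(c) and~(d) follow, with $a=2$.

\begin{lemma}\label{polar-lemma}
Let $g$ and $h$ be smooth functions of $\sigma_1,\dots,\sigma_r$, regarded as functions on $V_0$, and let subscripts denote derivatives with respect to the $\sigma_i$.
Then
\begin{equation}\label{gradient}
   \nabla g\cdot\nabla h=\sum_ig_ih_i
\end{equation}
and
\begin{equation}\label{laplacian}
   \Delta g=\sum_i\left(g_{ii}+\frac{g_i}{\sigma_i}\right)+2a\sum_{i<j}\frac{\sigma_ig_i-\sigma_jg_j}{\sigma_i^2-\sigma_j^2}.
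\end{equation}
Moreover, $\theta=\arg f$ satisfies
\[
   \Delta\theta=0,\qquad|\nabla\theta|^2=\sum_i\sigma_i^{-2},\qquad\nabla\theta\cdot\nabla g=0.
\]
\end{lemma}

\begin{proof}
The $\sigma_j$ are smooth on $V_0$, since their squares are simple positive roots of a polynomial with smooth coefficients.
Each $k\in U$ preserves $g$ and $h$ and changes $\theta$ by a constant.
So we may compute at a point $z=\sum\sigma_jc_j$ of $V_0$.
By~(c), $\nabla g(z)=\sum g_jc_j$, which gives~\eqref{gradient}.
By~(a), $f$ is positive on $\mathfrak a$ near $z$, so $\nabla\theta\cdot\nabla g=0$.

Since $\log f$ is locally holomorphic, $\theta$ is harmonic and $|\nabla\theta|=|\nabla\log|f||$.
Applying~\eqref{gradient} to $\log|f|=\sum\log\sigma_i$ gives the formula for $|\nabla\theta|^2$.

Finally, $\Delta g$ is $U$-invariant.
If $h$ has compact support in $V_0$, then by~(d) and~\eqref{gradient}, the identity $\int h\Delta g=-\int\nabla h\cdot\nabla g$ becomes
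\[
   \int h\,(\Delta g)\,W\,d\sigma=-\int\sum_ih_ig_i\,W\,d\sigma.
\]
Hence $\Delta g=W^{-1}\sum_i(Wg_i)_i$, which is~\eqref{laplacian}.
\end{proof}

\section{The Degree and the Singular Set}\label{degree-section}

The next proposition completes the proof of Theorem~\ref{matrix-intro-theorem}.

\begin{proposition}\label{degree-proposition}
The polynomial $p=\Real\det$ on $\CC^{d\times d}$ is irreducible, and it divides every real polynomial that vanishes on $C_d$.
\end{proposition}

\begin{proof}
The entries of $Z$ and of $Z'=\overline Z$ are independent linear coordinates on the complexification of $\RR^{2d^2}$, and
\[
   2p=\det Z+\det Z'.
\]
Suppose that $p=p_1p_2$ over $\CC$.
Since $p$ has degree one in $Z_{11}$, one factor, say $p_2$, does not involve $Z_{11}$.
Then $p_2$ divides the coefficient of $Z_{11}$ in $p$, so $p_2$ does not involve $Z'$.
Therefore $p_2$ divides each coefficient of $p$, regarded as a polynomial in $Z'$.
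One of those coefficients is $1/2$, so $p_2$ is constant.

An irreducible real polynomial that changes sign generates the ideal of polynomials vanishing on its real zero set~\cite[Theorem~4.5.1]{BCR}.
This gives the second assertion.
\end{proof}

\begin{proposition}\label{singular-proposition}
Suppose that $Z_0$ has rank $d-k$, where $1\le k\le d$.
Then $C_d$ has a unique tangent cone at $Z_0$, and it is congruent to
\[
   C_k\times\RR^{2(d^2-k^2)}.
\]
The singular set of $C_d$ consists of the matrices of rank at most $d-2$.
If $d\ge2$, then $C_d$ is not invariant under translation along any line.
\end{proposition}

\begin{proof}
The isometries $Z\mapsto k_1Zk_2$ with $k_1,k_2$ unitary and $\det(k_1k_2)=1$ preserve the determinant.
Using them, we may assume that $Z_0$ is diagonal, with first $k$ entries zero and the others positive.
Let $\lambda$ be the product of the positive entries, and let $\zeta'$ be the upper left $k\times k$ block of a matrix $\zeta$.
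Then
\begin{equation}\label{blow-up}
   t^{-k}\det(Z_0+t\zeta)\to\lambda\det\zeta'
\end{equation}
smoothly on compact sets as $t\downarrow0$.
Thus the dilates of $\{\Real\det>0\}$ about $Z_0$ converge in $L^1_{\rm loc}$ to $\{\Real\det\zeta'>0\}$.
This identifies the tangent cone.
By Proposition~\ref{degree-proposition}, it is not a hyperplane if $k\ge2$.
At matrices of rank at least $d-1$, the differential of $\det$ is nonzero, so $C_d$ is smooth there.

If $C_d$ is invariant under translation along the line spanned by $v$, then $\partial_vp$ vanishes on $C_d$.
It has degree less than $d$, so it is zero by Proposition~\ref{degree-proposition}.
Hence the holomorphic polynomial $\partial_v\det$ is zero, that is, $\tr(Z^{-1}v)=0$ for all invertible $Z$.
Therefore $v=0$.
\end{proof}

\section{Density}\label{density-section}

Let $\Theta(C)$ be the density at the origin of the cone $C=\{\Real f=0\}$ in $V$.

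\begin{proposition}\label{density-proposition}
$\Theta(C)\ge\sqrt r$.
\end{proposition}

\begin{proof}
The density of a cone equals its Gaussian area (see~\cite[Lemma~10]{white}):
\[
   \Theta(C)=(4\pi)^{-(N-1)/2}\int_Ce^{-|z|^2/4}\,d\Hh^{N-1}.
\]
As $t$ runs from $0$ to $\pi$, the congruent cones $e^{it/r}C$ sweep out $V\setminus K$ exactly once.
Away from $K$, they are the level sets of $\theta$ modulo $\pi$.
By the coarea formula and Lemma~\ref{polar-lemma},
\[
   \pi\,\Theta(C)=\sqrt{4\pi}\int_V|\nabla\theta|\,d\gamma\ge\sqrt{4\pi}\int_V\sigma_r^{-1}\,d\gamma,
\]
where $\gamma$ is the probability measure $(4\pi)^{-N/2}e^{-|z|^2/4}\,dz$.

By property~(d), the numbers $x_i=\sigma_i^2$ have joint density proportional to
\[
   \prod_{i<j}(x_i-x_j)^a\,\exp\left(-\tfrac14\sum x_i\right)
\]
on $\{x_1>\dots>x_r>0\}$.
Shifting all the $x_i$ by $s$ shows that $\gamma\{x_r>s\}=e^{-rs/4}$.
(For $a=2$ this is Edelman's formula~\cite{edelman}.)
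Thus
\[
   \int_V\sigma_r^{-1}\,d\gamma=\int_0^\infty s^{-1/2}\,\frac r4\,e^{-rs/4}\,ds=\frac{\sqrt{\pi r}}2,
\]
and the proposition follows.
\end{proof}

\section{Symmetric Matrices}

It remains to prove the ``only if'' part of Theorem~\ref{general-intro-theorem}.
The algebras with $a=1$ are the spaces of symmetric matrices; the case $n=3$ in the last line of the table is the space of symmetric $2\times2$ matrices.

\begin{theorem}
Let $V$ be the space of complex symmetric $r\times r$ matrices, where $r\ge2$, and let $C=\{\Real\det=0\}$.
Then there is a smooth function $\phi$, compactly supported in the regular part of $C$, such that
\begin{equation}\label{unstable}
   \int|\nabla\phi|^2<\int|A|^2\phi^2,
\end{equation}
where $A$ is the second fundamental form.
In particular, $C$ is not area-minimizing.
\end{theorem}

\begin{proof}
For $r=2$, there are unitary coordinates in which $\det=\frac12(z_1^2+z_2^2+z_3^2)$.
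So in this case $C$ is the five-dimensional cone
\[
   \Gamma=\{(x,y)\in\RR^3\times\RR^3:|x|=|y|\}.
\]
On $\Gamma$ we have $|A|^2=4/\rho^2$, where $\rho$ is the distance to the origin.
The sharp constant in Hardy's inequality on $\Gamma$ is $9/4$, which is less than $4$.
Hence~\eqref{unstable} holds for some $\phi$ on $\Gamma\setminus\{0\}$, as in~\cite{simons}.
Multiplying by a sufficiently wide cutoff function on $\RR^\ell$ gives such a $\phi$ on $(\Gamma\setminus\{0\})\times\RR^\ell$, for any $\ell$.

For general $r$, let $Z_0$ be the diagonal matrix with entries $0,0,1,\dots,1$.
Then~\eqref{blow-up} holds with $k=2$.
Therefore the dilates of $C$ about $Z_0$ converge to $\Gamma\times\RR^{N-6}$, and the convergence is smooth on compact subsets of $(\RR^6\setminus\{0\})\times\RR^{N-6}$.
The strict inequality~\eqref{unstable} thus holds for a suitable function on one of the dilates, and hence, by scaling, on $C$.
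\end{proof}

\end{document}
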